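\documentclass[11pt]{amsart}

\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\BC}{\mathbf{C}}
\newcommand{\BR}{\mathbf{R}}
\newcommand{\BZ}{\mathbf{Z}}
\newcommand{\BN}{\mathbf{N}}
\newcommand{\BS}{\mathbf{S}}
\newcommand{\BE}{\mathbf{E}}
\newcommand{\BP}{\mathbf{P}}
\newcommand{\Chat}{\widehat{\BC}}
\newcommand{\re}{\mathrm{e}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\Dsph}{D^{\mathrm{sph}}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title[The conformal dimension of the Brownian sphere]{A short proof that the conformal dimension of the Brownian sphere is two}
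\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The conformal dimension of a metric space measures how far its Hausdorff dimension can be lowered by a quasisymmetric change of metric. Miller and Tian showed that for the Brownian sphere, whose Hausdorff dimension is $4$, it equals $2$. We give a short proof of this theorem. Up to a bounded factor, the new metric is given by an explicit formula, which counts the nested Euclidean disks around a pair of points on which the Liouville quantum gravity (LQG) metric has bounded distortion. The same proof shows that the $\gamma$-LQG sphere has conformal dimension $2$ for every $\gamma \in (0,2)$, as Miller and Tian conjectured.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\setlength{\parindent}{0pt}
\setlength{\parskip}{0.5\baselineskip plus 1pt minus 1pt}

\section{Introduction}

This paper concerns the \emph{Brownian sphere}, the random compact metric space which Le Gall \cite{LG13} and Miermont \cite{Mie13} obtained as the scaling limit of uniform quadrangulations. Almost surely, it is homeomorphic to $\BS^2$ \cite{LGP08} and has Hausdorff dimension $4$ \cite{LG07}. Miller and Sheffield \cite{MS20,MS21} identified it with the case $\gamma = \sqrt{8/3}$ of the \emph{$\gamma$-Liouville quantum gravity (LQG) sphere}. The latter is defined for each $\gamma \in (0,2)$ by a random metric on the Riemann sphere $\Chat$, built from the Gaussian free field (GFF).

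Recall that a homeomorphism $f \colon (X,d_X) \to (Y,d_Y)$ is called \emph{quasisymmetric} when, for some increasing homeomorphism $\eta$ of $[0,\infty)$,
\begin{equation*}
    \frac{d_Y(f(x),f(z))}{d_Y(f(y),f(z))} \le \eta\!\left(\frac{d_X(x,z)}{d_X(y,z)}\right), \quad \forall \text{ distinct } x,y,z \in X.
\end{equation*}
Taking the infimum of the Hausdorff dimension over all quasisymmetric images of $X$ gives Pansu's \emph{conformal dimension} \cite{Pan89}; see \cite{MacT10} for an introduction. Hausdorff dimension is never smaller than topological dimension \cite[Chapter~VII]{HW41}, so a metric space homeomorphic to $\BS^2$ has conformal dimension at least $2$. Miller and Tian proved that the Brownian sphere achieves this bound.

\begin{theorem}[Miller--Tian \cite{MT26a}]\label{thm:main}
    The conformal dimension of the Brownian sphere is almost surely equal to $2$.
\end{theorem}

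Our purpose is to give a much shorter proof. It uses nothing specific to $\gamma = \sqrt{8/3}$, and so it also establishes the following statement, which was conjectured in \cite[Section~1]{MT26a}.

\begin{theorem}\label{thm:LQG}
    For each $\gamma \in (0,2)$, the conformal dimension of the $\gamma$-LQG sphere is almost surely equal to $2$.
\end{theorem}

Let us mention some other results on the quasisymmetric geometry of random fractals.
\begin{itemize}
    \item The Brownian sphere has no quasisymmetric embedding into a doubling space \cite{Tro21}. In particular, Theorem~\ref{thm:main} cannot be proved by mapping it to the round sphere.
    \item The Brownian sphere has no quasisymmetric automorphism besides the identity, and two independent copies are not quasisymmetrically equivalent \cite{MT26c}.
    \item The Brownian tree has conformal dimension $1$ \cite{MT26b}. By contrast, no quasisymmetric mapping lowers the dimension of the graph of Brownian motion \cite{BHL25}.
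\end{itemize}

\subsection{Outline of the proof}

Let $D$ be the LQG metric on $\Chat$. We call a Euclidean disk $B$ \emph{good} if points of the doubled disk $2B$ which are not too close in the Euclidean sense are at $D$-distance at least a fixed fraction of $\diam(B;D)$. For a set $E$, let $G(E)$ be the largest length of a nested sequence of good disks containing $E$, where each disk is required to contain the double of the next. We assign to $E$ the weight
\begin{equation*}
    w(E) = \theta^{G(E)} \diam(E;D)^\delta,
\end{equation*}
with $\theta$ slightly larger than $1/2$ and $\delta > 0$ small. The proof has two independent halves.

The first half is deterministic. For \emph{every} geodesic metric $D$ inducing the topology of $\Chat$, the function $w(\{x,y\})$ is comparable to a metric $\widetilde D$ which is quasisymmetrically equivalent to $D$. Quasisymmetry holds because a geodesic pays a definite price for leaving each good disk. Comparability with a metric holds because every path contains well-separated subpaths whose weights add up to at least its own.

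The second half is an exponential moment bound for the number of bad disks among $n$ concentric dyadic disks. It shows that a Euclidean disk of radius $2^{-n}$ has $\widetilde D$-diameter not much larger than $\theta^n$, in the sense of $p$-th moments, for $p$ slightly larger than $2$. Summing over a grid of about $4^n$ such disks then bounds the Hausdorff dimension of $\widetilde D$ by $p$.

The closest earlier work is \cite{MT26a}, which contains the only other proof of Theorem~\ref{thm:main} known to us. We take from it the plan of using the LQG embedding to define weights which shrink at the Euclidean rate at good scales, and of concluding by a first moment bound. Building a metric from weights which admit no shortcuts is the method of Keith--Laakso \cite{KL04} and Carrasco Piaggio \cite{CP13}, and the induction in Lemma~\ref{lem:cover} is in the spirit of Frink's metrization argument \cite{Fri37}. Counting good concentric annuli is a standard technique for the LQG metric (see \cite[Lemma~3.1]{GM20}), and our decoupling inequality is an analogue of the checkerboard estimate of Guerra--Rosen--Simon \cite{GRS75}.

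The simplification comes from the choice of weight. In \cite{MT26a}, weights are attached to $D$-balls. They have to be regularized inductively on a hyperbolic filling, and they are estimated through the Brownian plane, boundary lengths of filled metric balls, conformal moduli of metric bands, and space-filling SLE. The weight $w$ needs no regularization and is estimated on deterministic Euclidean disks, so none of these tools appears here. We use no result of \cite{MT26a}. Beyond the definitions and the identification of the Brownian sphere with an LQG sphere, we quote two results: a moment bound for the LQG diameter of one fixed set, and a H\"older inequality for Gaussian vectors.

Section~\ref{section:background} states these inputs. Section~\ref{section:estimates} bounds the number of bad disks, and Section~\ref{section:metric} constructs $\widetilde D$. The two are combined in Section~\ref{section:proof}.

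\section{Background on the Gaussian free field and Liouville quantum gravity}\label{section:background}

\subsection{Notations and conventions}

We put $\BN = \{1,2,\dots\}$ and $[a,b]_\BZ = [a,b] \cap \BZ$. A \emph{disk} is always a closed Euclidean disk $B = \overline B_r(z) \subset \BC$ with $r > 0$, and then $2B = \overline B_{2r}(z)$. We put $A_{s,t} = \{x \in \BC : s < |x| < t\}$. A path is a continuous map on a compact interval, and is often identified with its image. For a metric $D$, the diameter of a set $E$ is $\diam(E;D)$, and $D(x,y;U)$ is the infimum of the $D$-lengths of the paths from $x$ to $y$ in $U$.

Throughout, $\gamma \in (0,2)$ is fixed, $d_\gamma$ is the Hausdorff dimension of the $\gamma$-LQG metric, $\xi = \gamma/d_\gamma$, and $Q = 2/\gamma + \gamma/2$. Since $\gamma < 2$,
\begin{equation}\label{eq:Q}
    2 < Q < 4/\gamma.
\end{equation}

\subsection{The Gaussian free field}

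The \emph{whole-plane GFF} is the centered Gaussian random distribution $\Phi$ with
\begin{equation*}
    \Cov(\langle\Phi,f\rangle, \langle\Phi,g\rangle) = -\iint \log|x-y| \, f(x) g(y) \, \rd x \, \rd y
\end{equation*}
for test functions $f,g$ of integral zero. Its average over the circle with center $z$ and radius $r$ is denoted by $\Phi_r(z)$, and we fix the additive constant by $\Phi_1(0) = 0$. For an annulus $W = A_{s,t}$, let $\mathcal F_W$ be the $\sigma$-algebra generated by the null sets and by the variables $\langle\Phi,f\rangle$ with $f \in C_c^\infty(W)$ and $\int f = 0$. We need three standard facts.
\begin{enumerate}[label=(G\arabic*)]
    \item\label{G1} For $z \in \BC$ and $r > 0$, the field $\Phi^{z,r} = \Phi(r\,\cdot + z) - \Phi_r(z)$ has the law of $\Phi$.
    \item\label{G2} For $0 < r < R$, the variable $\Phi_r(0) - \Phi_R(0)$ is centered Gaussian with variance $\log(R/r)$. It is independent of the restriction of $\Phi^{0,r}$ to $\{|x| < 1\}$.
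    \item\label{G3} If $s < r < t$, then the restriction of $\Phi - \Phi_r(0)$ to $W = A_{s,t}$ is $\mathcal F_W$-measurable.
\end{enumerate}

The following Gaussian H\"older inequality is a form of the Brascamp--Lieb inequality. It is the case of equal exponents and indicator functions in \cite[Theorem~1(i)]{CDP15}.

\begin{theorem}\label{thm:Holder}
    Let $X_1,\dots,X_m$ be centered, jointly Gaussian, finite-dimensional random vectors, and let $\beta \in (0,1)$. Suppose that $\Var(\sum_i v_i \cdot X_i) \le \beta^{-1} \sum_i \Var(v_i \cdot X_i)$ for all deterministic vectors $v_1,\dots,v_m$. Then $\BP[\bigcap_i E_i] \le \prod_i \BP[E_i]^\beta$ for all events $E_i \in \sigma(X_i)$.
\end{theorem}

\subsection{The LQG metric and the LQG sphere}

For a length metric $D$ and a continuous function $f$, let $\re^{\xi f} \cdot D$ be the metric obtained by taking the infimum, over paths in the domain of $f$, of the integral of $\re^{\xi f}$ against $D$-length. The \emph{$\gamma$-LQG metric} $D_\Phi$ was constructed in \cite{DDDF20,GM21}. It is characterized, up to a deterministic factor, by the following almost sure properties \cite[Theorem~1.2]{GM21}.
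\begin{enumerate}[label=(M\arabic*)]
    \item\label{M1} $D_\Phi$ is a length metric on $\BC$ which induces the Euclidean topology.
    \item\label{M2} For each deterministic open set $U$, the metric $D_\Phi(\cdot,\cdot;U)$ is determined by $\Phi|_U$.
    \item\label{M3} $D_{\Phi+f} = \re^{\xi f} \cdot D_\Phi$ for all continuous $f \colon \BC \to \BR$.
    \item\label{M4} For deterministic $z$ and $r$, we have $D_\Phi(rx+z,ry+z) = D_{\Phi(r\,\cdot+z) + Q\log r}(x,y)$ for all $x,y$.
\end{enumerate}
By \ref{M3} and \ref{M4}, for deterministic $z$ and $r$, almost surely
\begin{equation}\label{eq:scaling}
    D_\Phi(rx+z,ry+z) = r^{\xi Q} \re^{\xi\Phi_r(z)} D_{\Phi^{z,r}}(x,y), \quad \forall x,y \in \BC.
\end{equation}
The only estimate for $D_\Phi$ that we quote is \cite[Theorem~1.8]{DFGPS20}.

\begin{theorem}\label{thm:moment}
    Let $U \subset \BC$ be open, and let $A \subset U$ be compact, connected, and not a single point. Then $\sup_{x,y \in A} D_\Phi(x,y;U)$ has a finite moment of each order $s \in (0, 4d_\gamma/\gamma^2)$.
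\end{theorem}

We next recall the \emph{$\gamma$-LQG sphere} of \cite{DMS21}. Independently of $\Phi$, sample $e$ from the excursion measure of a Bessel process of dimension $4 - 8/\gamma^2$. Let $(R_t)_{t \in \BR}$ be $(2/\gamma)\log e$, parameterized by its quadratic variation. The field of the sphere is obtained by replacing the radial part of $\Phi$ by $R$ in cylindrical coordinates. On $\BC \setminus \{0\}$ it is thus $\Phi + f$, where $f$ is the continuous function
\begin{equation*}
    f(x) = R_{-\log|x|} - \Phi_{|x|}(0) - Q\log|x|.
\end{equation*}
This defines an infinite measure on surfaces. The unit area sphere is obtained by conditioning the LQG area to be at least $1$, and then adding to $f$ the constant which makes the area equal to $1$. Almost sure properties of $\Phi$ remain almost sure after this conditioning.

The metric $\Dsph$ of the sphere is $\re^{\xi f} \cdot D_\Phi$ on $\BC \setminus \{0\}$. It extends to a geodesic metric on $\Chat$ which induces the usual topology.\footnote{We recall why. One has $R_t/|t| \to -(Q-\gamma) < 0$ as $|t| \to \infty$. By \eqref{eq:scaling}, Theorem~\ref{thm:moment}, and the Borel--Cantelli lemma, the $\Dsph$-diameter of $\{\re^{j} \le |x| \le \re^{j+1}\}$ is therefore at most $\re^{-\xi(Q-\gamma)|j| + o(|j|)}$, which is summable over $j \in \BZ$. Hence the completion adds exactly the points $0$ and $\infty$. It is a compact length space, and so it is geodesic.} For $\gamma = \sqrt{8/3}$, the space $(\Chat,\Dsph)$ has the law of the Brownian sphere, up to a deterministic factor in the metric. This is the main result of \cite{MS21}, whose metric agrees with the one above by \cite[Corollary~1.4]{GM21}. Thus Theorem~\ref{thm:main} is a special case of Theorem~\ref{thm:LQG}.

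The following observation will let us pass from the GFF to the sphere.

\begin{lemma}\label{lem:comparison}
    Almost surely, for every $x \in \BC \setminus \{0\}$ there are a neighborhood $V$ of $x$ and a number $c > 0$ such that $cD_\Phi \le \Dsph \le 2cD_\Phi$ on $V \times V$.
\end{lemma}

\begin{proof}
    Choose $c > 0$ and an open neighborhood $W \subset \BC \setminus \{0\}$ of $x$ on which $c \le \re^{\xi f} \le 2c$. Choose $V$ so small that, for each of the two metrics, its diameter is less than its distance to the complement of $W$. For both metrics, distances between points of $V$ can then be computed using only paths in $W$.
\end{proof}

\section{Estimates for the number of bad disks}\label{section:estimates}

This section contains the probabilistic half of the argument. We define good disks and state the main estimate. We then prove a decoupling inequality in Section~\ref{subsection:decoupling} and deduce the estimate in Section~\ref{subsection:counting}.

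\begin{definition}\label{def:good}
    Let $D$ be a metric on $\BC$ or $\Chat$, let $N \in \BN$, and let $M \ge 1$. A disk $B$ of radius $r \le 1$ is \emph{$(N,M)$-good} for $D$ if
    \begin{equation*}
        D(x,y) \ge \diam(B;D)/M, \quad \forall x,y \in 2B \text{ with } |x-y| \ge r/N.
    \end{equation*}
\end{definition}

\begin{proposition}\label{prop:bad}
    For each $p \in (0,Q^2/2)$, $N \in \BN$, and $\varepsilon > 0$, there is $M \ge 1$ with the following property. Let $b_n(z)$ be the number of $k \in [1,n]_\BZ$ such that $\overline B_{2^{-k}}(z)$ is not $(N,M)$-good for $D_\Phi$. Then
    \begin{equation*}
        \BE\bigl[2^{p\, b_n(z)}\bigr] \le (1+\varepsilon)^n, \quad \forall z \in \BC, \ \forall n \in \BN.
    \end{equation*}
\end{proposition}

\subsection{Decoupling concentric annuli}\label{subsection:decoupling}

Events in widely separated annuli satisfy the product rule as an upper bound, with an arbitrarily small loss in the exponent.

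\begin{lemma}\label{lem:decoupling}
    For each $\beta \in (0,1)$ there is $\rho \in (0,1)$ with the following property. Let $W_i = A_{s_i,t_i}$, $i \in [1,m]_\BZ$, be annuli with $t_{i+1} \le \rho s_i$ for $i < m$, and let $E_i \in \mathcal F_{W_i}$. Then $\BP[\bigcap_i E_i] \le \prod_i \BP[E_i]^\beta$.
\end{lemma}

\begin{proof}
    Let $f_i \in C_c^\infty(W_i)$ have integral zero. Put $X_i = \langle\Phi,f_i\rangle$ and $u_i = -\log|\cdot| * f_i$. By Green's formula, $\Cov(X_i,X_j) = \frac1{2\pi}\int \nabla u_i \cdot \nabla u_j$.

    Fix $i < j$ and put $r = \sqrt{s_it_j}$, so that $(r/s_i)^2 = (t_j/r)^2 \le \rho^{j-i}$. The function $u_i$ is harmonic on $\{|x| < s_i\}$. Hence $|\nabla u_i|^2$ is subharmonic there, and its mean over $\{|x| < r\}$ is at most its mean over $\{|x| < s_i\}$. The function $u_j$ is harmonic on $\{|x| > t_j\}$ and vanishes at $\infty$, so the same reasoning applies to it after the inversion $x \mapsto 1/x$, which preserves Dirichlet energy. This gives
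    \begin{equation*}
        \int_{|x|<r} |\nabla u_i|^2 \le \rho^{j-i} \int_\BC |\nabla u_i|^2 \quad \text{and} \quad \int_{|x|>r} |\nabla u_j|^2 \le \rho^{j-i} \int_\BC |\nabla u_j|^2.
    \end{equation*}
    Applying the Cauchy--Schwarz inequality on each side of the circle $\{|x| = r\}$, we get
    \begin{equation*}
        |\Cov(X_i,X_j)| \le 2\rho^{(j-i)/2} \sqrt{\Var(X_i)\Var(X_j)} \le \rho^{(j-i)/2} \bigl(\Var(X_i) + \Var(X_j)\bigr).
    \end{equation*}
    Therefore
    \begin{equation*}
        \Var\Bigl(\sum_i X_i\Bigr) \le \Bigl(1 + \frac{4\sqrt\rho}{1-\sqrt\rho}\Bigr) \sum_i \Var(X_i).
    \end{equation*}
    Choose $\rho$ so that the factor on the right is at most $\beta^{-1}$. As the $f_i$ were arbitrary, Theorem~\ref{thm:Holder} gives the lemma when each $E_i$ depends on finitely many of the variables generating $\mathcal F_{W_i}$. Every event of $\mathcal F_{W_i}$ can be approximated in probability by such events, and the general case follows.
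\end{proof}

\subsection{Counting bad disks}\label{subsection:counting}

Whether a disk is good is not decided by the field in an annulus, since a large diameter may be caused by a much smaller scale. The idea is to blame each bad disk on an event involving $\ell$ further scales, whose probability is roughly $2^{-\ell Q^2/2}$. We then give up on all of these scales. This costs a factor of order $2^{p\ell}$, which is affordable because $p < Q^2/2$.

\begin{proof}[Proof of Proposition~\ref{prop:bad}]
    Multiplying a metric by a constant does not change its good disks. By \ref{G1} and \eqref{eq:scaling}, we may therefore take $z = 0$.

    \emph{Step 1: Local events.} For $k \in \BN$, put $r_k = 2^{2-k}$, $S_k = r_k^{\xi Q}\re^{\xi\Phi_{r_k}(0)}$, and $D_k = D_{\Phi^{0,r_k}}$. Then $D_\Phi(r_kx,r_ky) = S_kD_k(x,y)$ by \eqref{eq:scaling}. Let $U = A_{1/(32N),1}$ and
    \begin{align*}
        Y_k &= \sup\bigl\{D_k(x,y;U) : |x|,|y| \in [\tfrac18,\tfrac14]\bigr\}, \\
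        Z_k &= \inf\bigl\{D_k(x,y) : |x| \in [\tfrac1{8N},\tfrac12], \ |x-y| \ge \tfrac1{16N}\bigr\}.
    \end{align*}
    In computing $Z_k$, we may stop each path from $x$ when it first reaches Euclidean distance $1/(16N)$ from $x$, and the stopped path lies in $U$. Hence $Z_k > 0$ by \ref{M1} and compactness. Moreover, by \ref{M2}, the pair $(Y_k,Z_k)$ is a fixed function of $\Phi^{0,r_k}|_U$.

    The disk $B = \overline B_{2^{-k}}(0)$ is the closure of the union of the sets $\{r_j/8 \le |x| \le r_j/4\}$, $j \ge k$, and consecutive ones intersect. Also, if $x,y \in 2B$ and $|x-y| \ge 2^{-k}/N = r_k/(4N)$, then one of the two points has modulus in $[r_k/(8N), r_k/2]$. For such $x,y$ we thus have
    \begin{equation}\label{eq:YZ}
        \diam(B;D_\Phi) \le \sum_{\ell \ge 0} S_{k+\ell}Y_{k+\ell} \quad \text{and} \quad D_\Phi(x,y) \ge S_kZ_k.
    \end{equation}
    Let $K \ge 1$, to be chosen in Step~2, and put $M = 2K^2$. Define
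    \begin{equation*}
        E_{k,0} = \{Y_k > K\} \cup \{Z_k < 1/K\}, \qquad E_{k,\ell} = \bigl\{S_{k+\ell}Y_{k+\ell} > K(\ell+1)^{-2}S_k\bigr\} \quad (\ell \ge 1).
    \end{equation*}
    If none of the events $E_{k,\ell}$, $\ell \ge 0$, occurs, then $\diam(B;D_\Phi) \le 2KS_k \le MS_kZ_k$, and so $B$ is $(N,M)$-good by \eqref{eq:YZ}. By \ref{G3},
    \begin{equation}\label{eq:measurable}
        E_{k,\ell} \in \mathcal F_{W_{k,\ell}}, \quad \text{where } W_{k,\ell} = A_{r_{k+\ell}/(32N),\, 2r_k}.
    \end{equation}

    \emph{Step 2: Their probabilities.} By \ref{G1}, $q_\ell = \BP[E_{k,\ell}]$ does not depend on $k$. Put $s = Q/\xi$. By \eqref{eq:Q} we have $s < 4d_\gamma/\gamma^2$, so $\BE[Y_1^s] < \infty$ by Theorem~\ref{thm:moment}. (For the Brownian sphere, $s = 5$ and $4d_\gamma/\gamma^2 = 6$.) In particular, $q_0 \to 0$ as $K \to \infty$. For $\ell \ge 1$, \ref{G2} shows that
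    \begin{equation*}
        (S_{k+\ell}/S_k)^s = 2^{-\ell Q^2} \exp\bigl(Q(\Phi_{r_{k+\ell}}(0) - \Phi_{r_k}(0))\bigr)
    \end{equation*}
    has mean $2^{-\ell Q^2/2}$ and is independent of $Y_{k+\ell}$. Markov's inequality gives
    \begin{equation*}
        q_\ell \le K^{-s} (\ell+1)^{2s} \, 2^{-\ell Q^2/2} \, \BE[Y_1^s], \quad \forall \ell \ge 1.
    \end{equation*}
    Choose $\beta \in (0,1)$ with $\beta Q^2/2 > p$. Let $\rho$ be given by Lemma~\ref{lem:decoupling}, and choose $L \in \BN$ with $64N2^{-L} \le \rho$. None of these choices depends on $K$. By the bounds on $q_\ell$, we can now fix $K$ so large that
    \begin{equation}\label{eq:small}
        \sum_{\ell \ge 0} 2^{p(\ell+L)} q_\ell^\beta \le \varepsilon.
    \end{equation}

    \emph{Step 3: Summation.} Say that a sequence of pairs $(k_i,\ell_i)_{i=1}^m$, with $m \ge 0$, $k_i \in [1,n]_\BZ$, and $\ell_i \ge 0$, is \emph{separated} if $k_{i+1} \ge k_i + \ell_i + L$ for $i < m$. By the choice of $L$, the annuli $W_{k_i,\ell_i}$ of a separated sequence satisfy the hypothesis of Lemma~\ref{lem:decoupling}.

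    Call $k \in [1,n]_\BZ$ bad if it is counted by $b_n(0)$. Let $k_1$ be the least bad index. By Step~1, we can choose $\ell_1$ such that $E_{k_1,\ell_1}$ occurs. Let $k_2$ be the least bad index which is at least $k_1 + \ell_1 + L$, and continue until no bad index is left. This produces a separated sequence for which all the events $E_{k_i,\ell_i}$ occur. The intervals $[k_i, k_i+\ell_i+L)$ contain all bad indices, so $b_n(0) \le \sum_i (\ell_i + L)$. Summing over all separated sequences, including the empty one, we obtain
    \begin{equation*}
        2^{p\,b_n(0)} \le \sum_{(k_i,\ell_i)_i} \prod_i 2^{p(\ell_i+L)} \mathbf 1_{E_{k_i,\ell_i}}.
    \end{equation*}
    Now take expectations. By \eqref{eq:measurable}, Lemma~\ref{lem:decoupling}, and \eqref{eq:small},
    \begin{equation*}
        \BE\bigl[2^{p\,b_n(0)}\bigr] \le \sum_{m=0}^n \binom nm \Bigl(\sum_{\ell \ge 0} 2^{p(\ell+L)} q_\ell^\beta\Bigr)^m \le (1+\varepsilon)^n. \qedhere
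    \end{equation*}
\end{proof}

\section{Constructing a quasisymmetrically equivalent metric}\label{section:metric}

This section is deterministic, and uses only Definition~\ref{def:good} from the preceding ones. Let $D$ be a geodesic metric on $\Chat$ which induces the usual topology, and abbreviate $\Delta(E) = \diam(E;D)$.

\begin{definition}
    Given $N$ and $M$, a \emph{nest} of length $m$ around a set $E \subset \Chat$ is a sequence $B_1,\dots,B_m$ of disks which are $(N,M)$-good for $D$, all contain $E$, and satisfy $2B_{i+1} \subset B_i$ for $i < m$. The empty nest is allowed. If $E$ has at least two points, we let $G(E)$ be the largest length of a nest around $E$.
\end{definition}

The radii in a nest are at most $1$, and each is at most half of the previous one. Hence $G(E)$ is finite.

\begin{proposition}\label{prop:metric}
    For each $\theta \in (1/2,1)$ there is $N = N(\theta) \in \BN$ with the following property. For every $D$ as above and every $M \ge 1$, there are a metric $\widetilde D$ on $\Chat$ and a constant $C$ such that the identity $(\Chat,D) \to (\Chat,\widetilde D)$ is quasisymmetric and
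    \begin{equation*}
        \diam(E;\widetilde D) \le C\theta^{G(E)} \quad \text{for every set $E \subset \Chat$ with at least two points.}
    \end{equation*}
\end{proposition}

Given $\theta$, we choose an integer $a \ge 2$ and define $N$ by the first two conditions below. Given $M$, we then define $\delta > 0$ by the third:
\begin{equation}\label{eq:parameters}
    (2\theta)^{a+4} \ge 64, \qquad N = 2^a, \qquad (3M)^\delta = 2\theta.
\end{equation}
The \emph{weight} of a set $E$ with at least two points is
\begin{equation*}
    w(E) = \theta^{G(E)} \Delta(E)^\delta,
\end{equation*}
and smaller sets have weight $0$. Enlarging $E$ can only decrease $G(E)$, so $w$ is monotone under inclusion. We also put $\eta(t) = 2^{1+Mt}\,t^\delta$, which is an increasing homeomorphism of $[0,\infty)$.

The first lemma says that $w$ satisfies the quasisymmetry inequality.

\begin{lemma}\label{lem:distortion}
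    If $E$ and $F$ intersect and each has at least two points, then
    \begin{equation*}
        w(E) \le \eta\bigl(\Delta(E)/\Delta(F)\bigr)\, w(F).
    \end{equation*}
\end{lemma}

\begin{proof}
    Put $g = G(E)$ and $m = G(F)$. Since $1 < \theta^{-1} < 2$, it is enough to show that
    \begin{equation}\label{eq:G-Lipschitz}
        m - g - 1 \le M\Delta(E)/\Delta(F).
    \end{equation}
    We may assume that $m \ge g+2$. Let $B_1,\dots,B_m$ be a nest around $F$, and let $x \in E \cap F$. As $G(E) = g$, there is a point $y \in E \setminus B_{g+1}$. For each $i \in [g+2,m]_\BZ$ we have $x \in B_i$ and $y \notin 2B_i$, so a geodesic from $x$ to $y$ crosses the open annulus between $\partial B_i$ and $\partial(2B_i)$. Since $B_i$ is good, this crossing has length at least $\Delta(B_i)/M \ge \Delta(F)/M$. The annuli are disjoint, and so $\Delta(E) \ge D(x,y) \ge (m-g-1)\Delta(F)/M$. This is \eqref{eq:G-Lipschitz}.
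\end{proof}

The next lemma is the key step. We try to replace a path by two pieces of it which are far apart. If this loses weight, then the path crosses the annulus around a good disk, and we cut it along Euclidean circles instead.

\begin{lemma}\label{lem:split}
    Every nonconstant path $P$ contains finitely many, and at least two, nonconstant subpaths whose mutual $D$-distances are at least $\Delta(P)/(3M)$ and whose weights add up to at least $w(P)$.
\end{lemma}

\begin{proof}
    Put $t = \Delta(P)$ and $g = G(P)$. Choose $x_1,x_2 \in P$ with $D(x_1,x_2) = t$. For $i = 1,2$, let $P_i$ be a subpath of $P$ which starts at $x_i$ and is stopped on first reaching $D$-distance $t/3$ from $x_i$. The $D$-diameters of $P_1$ and $P_2$, and the $D$-distance between them, are at least $t/3$. If $G(P_1)$ and $G(P_2)$ are both at most $g+1$, then \eqref{eq:parameters} gives
    \begin{equation*}
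        w(P_1) + w(P_2) \ge 2\theta^{g+1}(t/3)^\delta \ge w(P),
    \end{equation*}
    and we are done.

    Otherwise, we may assume that $m = G(P_1) \ge g+2$. Let $B_1,\dots,B_m$ be a nest around $P_1$, and write $B = B_{g+2} = \overline B_r(z)$. Any nest around $2B$, followed by $B_{g+2},\dots,B_m$, is a nest around $P_1$. By the maximality of $m$,
    \begin{equation}\label{eq:G2B}
        G(2B) \le g+1.
    \end{equation}
    Since $G(P) = g$, the path $P$ is not contained in $B_{g+1} \supset 2B$. It also meets $B$. Hence, for each $j \in [1,N/2]_\BZ$, it has a subpath $F_j$ which lies in the closed annulus
    \begin{equation*}
        \bigl\{x : r + (2j-2)r/N \le |x-z| \le r + (2j-1)r/N\bigr\} \subset 2B
    \end{equation*}
    and joins its two boundary circles. The Euclidean diameters of the $F_j$ and their mutual Euclidean distances are at least $r/N$. Since $B$ is good and contains $P_1$, their $D$-diameters and mutual $D$-distances are at least $\Delta(B)/M \ge t/(3M)$.

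    We \emph{claim} that $G(F_j) \le g+a+5$. Let $B_1',\dots,B_n'$ be a nest around $F_j$ with $n \ge a+5$. The radius of $B_n'$ is at least $r/(2N) = 2^{-a-1}r$, so the radius of $B_{n-a-3}'$ is at least $4r$. The latter disk meets $2B$, whose Euclidean diameter is $4r$. Hence $2B \subset 2B_{n-a-3}' \subset B_{n-a-4}'$, which shows that $n-a-4 \le G(2B)$. The claim now follows from \eqref{eq:G2B}.

    By the claim and \eqref{eq:parameters},
    \begin{equation*}
        \sum_{j=1}^{N/2} w(F_j) \ge 2^{a-1}\, \theta^{g+a+5} \Bigl(\frac t{3M}\Bigr)^\delta = \frac{(2\theta)^{a+4}}{64}\, w(P) \ge w(P). \qedhere
    \end{equation*}
\end{proof}

It follows that covering a path by many small sets is never much cheaper than covering it by itself.

\begin{lemma}\label{lem:cover}
    If a nonconstant path $P$ is covered by sets $E_1,\dots,E_n$, then $w(P) \le \eta(3M) \sum_{i=1}^n w(E_i)$.
\end{lemma}

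\begin{proof}
    We use induction on $n$. If some $E_i$ meets $P$ and has $\Delta(E_i) \ge \Delta(P)/(3M)$, then Lemma~\ref{lem:distortion} gives $w(P) \le \eta(3M)w(E_i)$. This includes the case $n = 1$.

    Otherwise, no $E_i$ meets two of the subpaths provided by Lemma~\ref{lem:split}. Each subpath is covered by those $E_i$ which meet it, and there are fewer than $n$ of these because there are at least two subpaths. Apply the induction hypothesis to each subpath and add up the resulting inequalities. Each $E_i$ is counted at most once, and the weights of the subpaths add up to at least $w(P)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:metric}]
    Define
    \begin{equation*}
        \widetilde D(x,y) = \inf\Bigl\{\sum_{i=1}^n w(E_i) : n \in \BN, \ E_1 \cup \dots \cup E_n \text{ contains a path from } x \text{ to } y\Bigr\}.
    \end{equation*}
    This function is symmetric, vanishes on the diagonal, and satisfies the triangle inequality. For $x \ne y$, we have
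    \begin{equation}\label{eq:comparable}
        \eta(3M)^{-1}\, w(\{x,y\}) \le \widetilde D(x,y) \le \eta(1)\, w(\{x,y\}).
    \end{equation}
    The lower bound follows from Lemma~\ref{lem:cover} and the monotonicity of $w$. For the upper bound, take $n = 1$ and let $E_1$ be a geodesic from $x$ to $y$. Then $\Delta(E_1) = D(x,y)$, and Lemma~\ref{lem:distortion} applies with $F = \{x,y\}$.

    By \eqref{eq:comparable}, $\widetilde D$ is a metric and $\widetilde D \le \eta(1)D^\delta$. The identity $(\Chat,D) \to (\Chat,\widetilde D)$ is thus continuous, and so it is a homeomorphism by compactness. By \eqref{eq:comparable} and Lemma~\ref{lem:distortion},
    \begin{equation*}
        \frac{\widetilde D(x,z)}{\widetilde D(y,z)} \le \eta(1)\,\eta(3M)\, \eta\!\left(\frac{D(x,z)}{D(y,z)}\right), \quad \forall \text{ distinct } x,y,z \in \Chat,
    \end{equation*}
    so it is quasisymmetric. Finally, \eqref{eq:comparable} and monotonicity give $\diam(E;\widetilde D) \le \eta(1)w(E) \le \eta(1)\Delta(\Chat)^\delta\, \theta^{G(E)}$.
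\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:LQG}}\label{section:proof}

As explained in Section~\ref{section:background}, it is enough to prove Theorem~\ref{thm:LQG}. The conformal dimension of $(\Chat,\Dsph)$ is at least its topological dimension, which is $2$. By \eqref{eq:Q} we have $Q^2/2 > 2$. It therefore remains to show, for each fixed $p \in (2,Q^2/2)$, that the conformal dimension is almost surely at most $p$.

Since $p > 2$, we can choose $\theta \in (1/2,1)$ and $\varepsilon > 0$ with $4(1+\varepsilon)\theta^p < 1$. Let $N = N(\theta)$ be given by Proposition~\ref{prop:metric}, and then let $M$ and $b_n(z)$ be given by Proposition~\ref{prop:bad}. Put $\Lambda_n = 2^{-n}(\BZ + i\BZ)$. Since $\theta^{-1} < 2$, for each $T \in \BN$ the whole-plane GFF satisfies
\begin{equation*}
    \BE\Biggl[\sum_{z \in \Lambda_n,\, |z| \le T} \theta^{p(n - b_n(z))}\Biggr] \le 9T^2\, 4^n\, \theta^{pn} (1+\varepsilon)^n.
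\end{equation*}
The right side is summable in $n$. Hence, almost surely,
\begin{equation}\label{eq:sum}
    \lim_{n \to \infty} \sum_{z \in \Lambda_n,\, |z| \le T} \theta^{p(n - b_n(z))} = 0, \quad \forall T \in \BN.
\end{equation}

Fix a realization of the $\gamma$-LQG sphere for which \eqref{eq:sum} and the conclusion of Lemma~\ref{lem:comparison} hold. Apply Proposition~\ref{prop:metric} to $D = \Dsph$, with $2M$ in place of $M$, and let $G$, $\widetilde D$, and $C$ be the resulting objects. We will show that $(\Chat,\widetilde D)$ has Hausdorff dimension at most $p$.

Let $x \in \BC \setminus \{0\}$, and let $V$ be as in Lemma~\ref{lem:comparison}. A disk $B$ with $2B \subset V$ which is $(N,M)$-good for $D_\Phi$ is $(N,2M)$-good for $\Dsph$. Choose $k_0 \in \BN$ such that $r = 2^{-k_0}$ satisfies $\overline B_{4r}(x) \subset V$. Let $n \ge k_0$ and $z \in \Lambda_n \cap \overline B_{2r}(x)$. The disks $\overline B_{2^{-k}}(z)$, $k \in [k_0,n]_\BZ$, have their doubles in $V$. Those which are $(N,M)$-good for $D_\Phi$ therefore form a nest around $\overline B_{2^{-n}}(z)$. Thus $G(\overline B_{2^{-n}}(z)) \ge n - k_0 - b_n(z)$, and \eqref{eq:sum} gives
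\begin{equation*}
    \sum_{z \in \Lambda_n \cap \overline B_{2r}(x)} \diam\bigl(\overline B_{2^{-n}}(z);\widetilde D\bigr)^p \le C^p\theta^{-pk_0} \sum_{z \in \Lambda_n \cap \overline B_{2r}(x)} \theta^{p(n - b_n(z))} \to 0 \quad \text{as } n \to \infty.
\end{equation*}
The disks on the left cover $\overline B_r(x)$, so this set has zero $p$-dimensional Hausdorff measure with respect to $\widetilde D$. Countably many such sets cover $\BC \setminus \{0\}$, which omits only two points of $\Chat$. Hence $(\Chat,\widetilde D)$ has Hausdorff dimension at most $p$. As $\widetilde D$ is quasisymmetrically equivalent to $\Dsph$, the conformal dimension is at most $p$. Letting $p$ decrease to $2$ along a sequence proves both theorems. \qed

\end{document}
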